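# Reset words of length (7/48 + o(1))n³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every synchronizing automaton with $n$ states, over any alphabet, has a reset word of length at most $(7/48+o(1))n^3$. Here $7/48=0.1458\ldots$, and the best previous coefficient was $0.1654$. The bound follows from a polynomial improvement for the first half of the synchronization process: for every fixed $\varepsilon>0$, some word of length $O(n^{5/2}\log n)$ maps the state set onto at most $(1/2+\varepsilon)n$ states. The main new tool is an encoding argument that steers many states at once.

## 1. Introduction

An *automaton* is a finite set $Q$ of $n$ states together with a finite alphabet whose letters act on $Q$ as maps. Words act on the right. The *rank* of a word $w$ is $\operatorname{rk}(w)=|Qw|$. A word of rank one is a *reset word*, and an automaton that has one is *synchronizing*.

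The Černý conjecture says that every synchronizing automaton has a reset word of length at most $(n-1)^2$. Černý's automata [1] attain this value. Don, Zantema and de Bondt [3] verified the conjecture for $n\le 6$ over all alphabets. They also studied the worst-case length $d(n,k)$ for alphabets of size $k$, and proved quadratic lower bounds for it. This paper concerns the general upper bound.

### Previous results

The known general bounds have the form $\alpha n^3+o(n^3)$.

| Source | $\alpha$ |
|---|---|
| Frankl [4] and Pin [7], 1982–83 | $1/6=0.1666\ldots$ |
| Szykuła [10], 2018 | $\approx 0.1664$ |
| Shitov [9], 2019 | $\approx 0.1654$ |
| **This paper** | $7/48=0.1458\ldots$ |

Shitov's bound is reported as the best known in [11] and, in December 2026, in [8].

Trahtman [12] announced the coefficient $7/48$ in 2011. His argument relied on a linear bound for the length of *avoiding words*, which are words $x$ with $q\notin Qx$ for a given state $q$. The bound he used is false [5]. Any linear bound for avoiding words would give $7/48$, but the best known one is quadratic [10, 11].

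The improvements in [9, 10] both shorten the word that reaches rank $n/2$. The Pin–Frankl bound for this task is about $0.0208\,n^3$, and Shitov's is about $0.0196\,n^3$. To my knowledge, no $o(n^3)$ bound was known even for reaching rank $(1-c)n$, for any fixed $c>0$.

### New results

**Theorem 1.** *Let $n\ge2$ and $0<\varepsilon\le 1/2$. Every synchronizing automaton with $n$ states has a word of rank at most $(1/2+\varepsilon)n$ and length at most*
$$1600\,\varepsilon^{-3/2}\,n^{5/2}\,\lceil\log_2 n\rceil .$$

**Theorem 2.** *Every synchronizing automaton with $n\ge 2$ states has a word of rank at most $n/2$ and length $O(n^{14/5}\log^{2/5}n)$. It has a reset word of length at most*
$$\frac{7}{48}\,n^3+O\!\left(n^{14/5}\log^{2/5}n\right).$$

The implied constants are absolute, so Theorem 2 bounds $d(n,k)$ uniformly in $k$. The bound on reset words is still cubic, and the Černý conjecture remains open.

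### Outline of the proof

Like Trahtman, we lower the rank of a word $w$ by *prepending* a word. If $\operatorname{rk}(w)>n/2$, then $w$ leaves some states unmerged with any other state. Each such state missing from $Qx$ lowers the rank of $xw$ by one. Earlier arguments remove one such state at a time. For fixed $\varepsilon$, we lower the rank by order $\sqrt n$ with a single word of length $O(n^2\log n)$.

Suppose that this is impossible. We derive two incompatible conclusions.

- Any set that is noticeably larger than an image $Qu$ it contains, with $u$ short, can be compressed quickly. This comes from the steering lemma of Section 3.
- Some image $Qu$, with $u$ short, can be modified slightly into a noticeably larger set that cannot be compressed for a long time. This comes from linear algebra and the graph lemma of Section 4.

## 2. Preliminaries

The *classes* of a word $w$ are the nonempty sets $\{p\in Q:pw=q\}$. They partition $Q$ into $\operatorname{rk}(w)$ parts. A set *misses* a class if it is disjoint from it. For every word $x$,
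$$\operatorname{rk}(xw)=\operatorname{rk}(w)-\#\{\text{classes of } w \text{ missed by } Qx\}. \tag{1}$$

For real $\ell\ge0$, call $X\subseteq Q$ *$\ell$-incompressible* if $|Xv|=|X|$ for all words $v$ with $|v|\le\ell$. Subsets of such a set are also $\ell$-incompressible. If $X$ is $\ell$-incompressible and $|v|\le \ell'\le\ell$, then $Xv$ is $(\ell-\ell')$-incompressible.

Let $G_\ell$ be the graph on $Q$ in which distinct states $p,q$ are adjacent if $pv=qv$ for some word $v$ with $|v|\le\ell$. The $\ell$-incompressible sets are exactly the independent sets of $G_\ell$. In any graph, $N(D)$ denotes the set of vertices that have a neighbour in $D$.

An automaton is *strongly connected* if every state can be mapped to every other state by some word. Such a word can be chosen of length less than $n$.

We use two published results.

**The Frankl–Pin bound** [4, 7]. *In a synchronizing automaton with $n$ states, for every set $S$ of $k\ge2$ states there is a word $v$ with $|Sv|<k$ and $|v|\le\binom{n-k+2}{2}$.*

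**Hall's theorem, deficiency form.** *In a bipartite graph with one side $A$, a maximum matching has size $|A|-\max_{I\subseteq A}(|I|-|N(I)|)$.*

We also need a form of Szykuła's avoid-or-compress lemma [10], whose method goes back to Pin. We include the proof.

**Lemma 3.** *Consider a strongly connected synchronizing automaton with $n\ge2$ states. If $X$ is $n$-incompressible and $q\in Q$, then $q\notin Xv$ for some word $v$ with $|v|\le n$.*

*Proof.* We may assume $X\ne\varnothing$. For a word $v$, define $f_v\in\mathbb R^Q$ by
$$f_v(p)=\#\{x\in X:xv=p\}.$$
Let $V_i$ be the span of the vectors $f_v$ with $|v|\le i$. Each letter $a$ induces a linear map that takes $f_v$ to $f_{va}$. So once $V_i=V_{i+1}$, the chain $V_0\subseteq V_1\subseteq\cdots$ is constant. Hence $V_n$ contains $f_v$ for every word $v$.

Suppose that $q\in Xv$ whenever $|v|\le n$. By incompressibility, $f_v(q)=1$ for all these words. Thus the linear equation
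$$|X|\,f(q)=\sum_{p\in Q}f(p)$$
holds for all $f\in V_n$. By strong connectivity, some reset word $v$ maps $Q$ to a state other than $q$. Its vector $f_v$ violates the equation, a contradiction. ∎

From now on, $\lambda=\lceil\log_2 n\rceil$.

## 3. Steering many states at once

In a strongly connected automaton we can steer one state to any target, but we have no control over where the other states go. The next lemma gives simultaneous control over a proportion of $m$ given states, at a cost linear in $m$. Its proof is an encoding argument in the spirit of entropy compression [6].

**Lemma 4 (steering).** *Consider a strongly connected automaton with $n\ge2$ states. Let $Z$ be a set of $m\ge1$ states, let $t=\lambda mn$, and let $A$ be a nonempty $t$-incompressible set. Then there are words $x,y$ with $|xy|\le t$ such that*
$$\#\{z\in Z: zxy\in Ay\}\ \ge\ \frac{m|A|}{2n}.$$

*Proof.* Let $M$ be the maximum of the left-hand side over all $x,y$ with $|xy|\le t$. Fix a linear order on $Z$. For all states $b,a$, fix a word $\pi(b,a)$ of length less than $n$ that maps $b$ to $a$. Put $k=\lambda m$.

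A *plan* is a sequence $(z_1,a_1),\dots,(z_k,a_k)$ of elements of $Z\times A$. There are $(m|A|)^k$ plans. Given a plan, define successively
$$b_r=z_r\,v_1\cdots v_{r-1},\qquad v_r=\pi(b_r,a_r)\qquad(r=1,\dots,k).$$
So step $r$ steers the current image of $z_r$ to $a_r$. The word $v_1\cdots v_k$ has length at most $kn=t$.

Define $f:Z\to Q$ by $f(z)=z\,v_1\cdots v_k$, and put
$$y_r=v_{r+1}\cdots v_k,\qquad Z_r=\{z\in Z:f(z)\in Ay_r\}.$$
Taking $x=v_1\cdots v_r$ and $y=y_r$ in the definition of $M$ gives $|Z_r|\le M$. Also $f(z_r)=a_ry_r$, so $z_r\in Z_r$. Let $j_r\in\{1,\dots,M\}$ be the position of $z_r$ in the ordered set $Z_r$.

We claim that the record
$$(f;\ b_1,j_1,\dots,b_k,j_k)$$
determines the plan. We decode it for $r=k,k-1,\dots,1$, starting from the empty word $y_k$. Suppose that $y_r$ is known.

1. The map $f$ and the word $y_r$ determine $Z_r$, and then $j_r$ determines $z_r$.
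2. The word $y_r$ is injective on $A$, because $|y_r|\le t$. So the equation $a_ry_r=f(z_r)$ determines $a_r$.
3. We now know $v_r=\pi(b_r,a_r)$, and hence $y_{r-1}=v_ry_r$.

This proves the claim. There are at most $n^m(nM)^k$ records, and $n^m\le2^k$. Therefore
$$(m|A|)^k\le(2nM)^k,$$
which gives $M\ge m|A|/(2n)$. ∎

## 4. A lemma on independent sets

Suppose that a partition of the vertices of a graph has noticeably more than $n/2$ classes. The next lemma finds one expanding independent set that is almost contained in every independent set meeting almost all classes. Property (a) is of the kind used in crown decompositions [2].

**Lemma 5.** *Let $0<\varepsilon\le1/2$ and $0\le K\le\varepsilon n/4$. Let $G$ be a graph on an $n$-element set $Q$, and fix a partition of $Q$ into at least $(1/2+\varepsilon)n$ classes. Call a set* good *if it is independent and misses at most $K$ classes. If a good set exists, then there is a nonempty independent set $I$ such that*

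*(a) $|N(D)\cap I|\ge(1+\varepsilon)|D|$ for every $D\subseteq N(I)$;*

*(b) $|I\setminus R|\le 2K/\varepsilon$ for every good set $R$.*

*Proof.* Fix a good set $T$. Starting from $B_0=\varnothing$, we construct sets $B_j\subseteq Q\setminus T$ such that
$$|B_j|\ge j\varepsilon n/2,\qquad |R\cap B_j|\le jK\ \text{ for every good } R. \tag{2}$$

Given $B_j$, let $A_j$ be the set of all $a\in T$ such that $a$ is the only element of its class outside $B_j$. At least $(1/2+\varepsilon)n-K$ classes meet $T$. Exactly $|A_j|$ of them have one element outside $B_j$, and the others have at least two. Hence
$$n-|B_j|\ge 2\big((1/2+\varepsilon)n-K\big)-|A_j|.$$
Since $K\le\varepsilon n/4$, this gives
$$|A_j|\ge|B_j|+\tfrac32\varepsilon n. \tag{3}$$
By (2), (3) and $|A_j|\le n$, we have
$$j+1\le 2/\varepsilon. \tag{4}$$

Let $R$ be good and let $a\in A_j\setminus R$. Then $R$ either misses the class of $a$ or meets it in an element of $B_j$. Distinct elements of $A_j$ lie in distinct classes, so
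$$|A_j\setminus R|\le K+|R\cap B_j|\le(j+1)K. \tag{5}$$

For $I\subseteq A_j$, put $\varphi(I)=|I|-(1+\varepsilon)|N(I)|$.

*Case 1: $\varphi$ takes a positive value.* Choose $I\subseteq A_j$ maximizing $\varphi$. It is nonempty, and it is independent because $I\subseteq T$. Property (b) follows from (4) and (5).

For $D\subseteq N(I)$, the set $I'=I\setminus N(D)$ satisfies $N(I')\subseteq N(I)\setminus D$. Thus
$$\varphi(I)\ge\varphi(I')\ge\varphi(I)-|N(D)\cap I|+(1+\varepsilon)|D|.$$
This proves (a), and we stop.

*Case 2: $\varphi\le0$ everywhere.* Then $|I|-|N(I)|\le\varepsilon|N(I)|\le\varepsilon n$ for all $I\subseteq A_j$. Since $T$ is independent, $N(A_j)\subseteq Q\setminus T$. By Hall's theorem, there is a matching of size at least $|A_j|-\varepsilon n$ between $A_j$ and $Q\setminus T$. Let $B_{j+1}$ be the set of its endpoints in $Q\setminus T$.

By (3), $|B_{j+1}|\ge|B_j|+\varepsilon n/2$. A good set $R$ cannot contain both ends of a matching edge, so (5) gives
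$$|R\cap B_{j+1}|\le|A_j\setminus R|\le(j+1)K.$$
Thus (2) holds for $j+1$, and we continue.

By (4), Case 2 cannot occur indefinitely. ∎

## 5. Lowering the rank by many states at once

Throughout this section, the automaton is strongly connected and synchronizing, $n\ge2$, and $1/n\le\varepsilon\le1/2$. Put
$$m=\lceil\sqrt{\varepsilon n}\,\rceil,\qquad t=\lambda mn,\qquad K=\frac{\varepsilon m}{4},\qquad \Lambda=\frac{200\lambda n^2}{\varepsilon}.$$
The numbers $K$ and $\Lambda$ need not be integers.

**Proposition 6.** *If $\operatorname{rk}(w)\ge(1/2+\varepsilon)n$, then there is a word $x$ such that*

*(i) $|x|\le nt$ and $\operatorname{rk}(xw)<\operatorname{rk}(w)-\varepsilon n$, or*

*(ii) $|x|\le\Lambda$ and $\operatorname{rk}(xw)<\operatorname{rk}(w)-K$.*

*Proof.* In this proof, "class" means a class of $w$. Suppose that the proposition fails. By (1), the following statements hold.

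- **(H1)** If $|x|\le nt$, then $Qx$ misses at most $\varepsilon n$ classes.
- **(H2)** If $|x|\le\Lambda$, then $Qx$ misses at most $K$ classes.

Define two more lengths,
$$L_0=\frac{nt}{K}=\frac{4\lambda n^2}{\varepsilon},\qquad L=\frac{22t}{\varepsilon^2}.$$
We have $m\le n$, $m^2\le4\varepsilon n$ and $mn\le t\le L$. Moreover,
$$2L_0+2mL=\frac{8\lambda n^2}{\varepsilon}+\frac{44\lambda m^2n}{\varepsilon^2}\le\frac{184\lambda n^2}{\varepsilon}\le\Lambda. \tag{6}$$

**Step 1: a large set that short words almost cover.** *There is a $t$-incompressible set $A$ with $|A|\ge\varepsilon n$ such that*
$$|A\setminus Qx|\le K\quad\text{whenever }|x|\le\Lambda. \tag{7}$$

At least $2\operatorname{rk}(w)-n\ge2\varepsilon n$ classes are singletons. Start with the empty word, and keep appending a word of length at most $t$ that lowers the rank, for as long as one exists. The result is a word of length at most $nt$ whose image is $t$-incompressible.

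By (H1), this image contains at least $\varepsilon n$ states that form singleton classes. Let $A$ be the set of these states. Then (7) follows from (H2).

**Step 2: extra states can be compressed quickly.** *Suppose that $|u|+t\le\Lambda$, that $Qu\subseteq U\subseteq Q$, and that $|U|\ge|Qu|+m$. Then some word $v$ with $|v|\le t$ satisfies $|Uv|\le|U|-K$.*

Choose $Z\subseteq U\setminus Qu$ with $|Z|=m$. Apply Lemma 4 to $Z$ and $A$, and put $v=xy$. This word maps at least $\varepsilon m/2=2K$ elements of $Z$ into $Ay$.

By (7), $|A\cap Qux|\ge|A|-K$. So $x$ maps at least $|A|-K$ elements of $Qu$ into $A$, and $v$ maps these elements into $Ay$.

The sets $Z$ and $Qu$ are disjoint. Hence $v$ maps at least $|A|+K$ elements of $U$ into the set $Ay$, which has at most $|A|$ elements. Therefore $|Uv|\le|U|-K$.

**Step 3: a short word whose image is hard to compress.** *There is a word $u$ with $|u|\le L_0+mL$ such that $Qu$ is $L$-incompressible.*

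Start with the empty word, and keep appending a word of length at most $t$ that lowers the rank by at least $K$, for as long as one exists. This happens at most $n/K$ times. We obtain a word $u_0$ with $|u_0|\le L_0$ such that
$$|Qu_0v|>|Qu_0|-K\quad\text{whenever }|v|\le t. \tag{8}$$

Now start from $u_0$ and keep appending a word of length at most $L$ that lowers the rank. Suppose that this can be done $m$ times. We then get a word $u'$ with $|u'|\le L_0+mL$ and $\operatorname{rk}(u')\le\operatorname{rk}(u_0)-m$. It follows that
$$Qu'u_0\subseteq Qu_0,\qquad |Qu'u_0|\le|Qu_0|-m.$$
By (6), $|u'u_0|+t\le\Lambda$. So Step 2 applies to the word $u'u_0$ and the set $U=Qu_0$, and it contradicts (8).

Hence the process stops after fewer than $m$ rounds, at a word $u$ with the required properties.

Fix this word $u$, and put $T=Qu$.

**Step 4: enlarging the incompressible set.** *There are a word $v$ with $|v|\le mn$ and an $(L-mn)$-incompressible set $X$ such that*
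$$|X|\ge|T|+m,\qquad |X\setminus Tv|\le 5m/\varepsilon. \tag{9}$$

We construct words $v_j$ and sets $X_j$, starting with the empty word $v_0$ and with $X_0=T$. Write
$$g_j=|X_j|-|T|,\qquad d_j=|X_j\setminus Tv_j|.$$
We maintain the conditions
$$|v_j|\le jn,\qquad X_j\text{ is }(L-jn)\text{-incompressible},\qquad g_j\ge j,\qquad d_j\le 2g_j/\varepsilon. \tag{10}$$
They hold for $j=0$. We stop as soon as $g_j\ge m$.

Suppose that $g_j<m$. Then $j+1\le m$, so $L-(j+1)n\ge0$. We work in the graph $G=G_{L-(j+1)n}$, with $Q$ partitioned into the classes of $w$.

For every word $x$ with $|x|\le(j+1)n$, the set $Tx=Qux$ is independent in $G$. By (6) and (H2), it misses at most $K$ classes. So all these sets are good in the sense of Lemma 5. That lemma applies because $K\le\varepsilon n/4$. It gives a nonempty independent set $I$ with property (a) such that
$$|I\setminus Tx|\le 2K/\varepsilon=m/2\quad\text{whenever }|x|\le(j+1)n. \tag{11}$$

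The set $X_j$ is $n$-incompressible. By Lemma 3, there is a word $y$ with $|y|\le n$ such that $Y=X_jy$ does not contain $I$. The set $Y$ is independent in $G$, and $|Y|=|X_j|$. Define
$$v_{j+1}=v_jy,\qquad D=Y\cap N(I),\qquad E=I\setminus Y,$$
$$X_{j+1}=(Y\setminus D)\cup E=(Y\setminus N(I))\cup I.$$
The last expression shows that $X_{j+1}$ is independent in $G$. So the first two conditions of (10) hold for $j+1$.

Since $Y$ is independent, $N(D)\cap I\subseteq E$. Property (a) therefore gives $|E|\ge(1+\varepsilon)|D|$. As $E\ne\varnothing$,
$$g_{j+1}-g_j=|E|-|D|\ge\frac{\varepsilon}{1+\varepsilon}|E|\ge\frac{\varepsilon}{2}|E|>0.$$
Also $|Y\setminus Tv_{j+1}|\le d_j$, so $d_{j+1}\le d_j+|E|$. Since the $g_j$ are integers, these inequalities give the last two conditions of (10) for $j+1$.

It remains to bound the change in a single round. Since $|Tv_{j+1}|\le|Y|$,
$$|Tv_{j+1}\setminus Y|\le|Y\setminus Tv_{j+1}|\le d_j.$$
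Together with (11), this gives
$$|E|\le|I\setminus Tv_{j+1}|+|Tv_{j+1}\setminus Y|\le m/2+d_j.$$
We assumed $g_j<m$, so $d_j\le2m/\varepsilon$. Hence
$$d_{j+1}\le2d_j+m/2\le5m/\varepsilon.$$

The construction stops after at most $m$ rounds. Its last word and set satisfy (9).

**Step 5: the contradiction.** Put $U=X\cup Tv$ and $s=\lceil20/\varepsilon^2\rceil$. Then
$$|U|\le|T|+5m/\varepsilon,\qquad sK\ge5m/\varepsilon,\qquad mn+st\le(s+1)t\le L.$$
In particular, $X$ is $st$-incompressible. So every word $y$ with $|y|\le st$ satisfies
$$|Uy|\ge|Xy|=|X|\ge|T|+m. \tag{12}$$

We construct words $y_0,\dots,y_s$ with $|y_i|\le it$ and $|Uy_i|\le|U|-iK$. Let $y_0$ be empty, and suppose that $y_i$ is given for some $i<s$.

The set $Uy_i$ contains $Quvy_i=Tvy_i$, which has at most $|T|$ elements. By (12), $|Uy_i|\ge|Quvy_i|+m$. By (6),
$$|uvy_i|+t\le L_0+mL+mn+st\le L_0+mL+L\le\Lambda.$$
So Step 2 applies to the word $uvy_i$ and the set $Uy_i$. Appending the word it provides to $y_i$ gives $y_{i+1}$.

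Finally, $|Uy_s|\le|U|-sK\le|T|$, which contradicts (12). ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

*The strongly connected case with $\varepsilon\ge1/n$.* Suppose that we already have a word of rank at most $(1/2+2\varepsilon)n$. Keep prepending words given by Proposition 6 until the rank is below $(1/2+\varepsilon)n$.

Alternative (i) occurs at most once. It costs at most
$$nt=\lambda mn^2\le2\lambda\varepsilon^{1/2}n^{5/2}$$
letters. Alternative (ii) occurs at most
$$\frac{\varepsilon n}{K}+1=\frac{4n}{m}+1\le5\sqrt{n/\varepsilon}$$
times, and it costs at most $\Lambda=200\lambda n^2/\varepsilon$ letters each time. So the total added length is at most $1002\,\lambda\varepsilon^{-3/2}n^{5/2}$.

Let $h\ge0$ be the largest integer with $2^h\varepsilon\le1/2$. The empty word has rank $n\le(1/2+2^{h+1}\varepsilon)n$. Starting from it, apply the procedure above successively with parameters $2^h\varepsilon,\,2^{h-1}\varepsilon,\dots,\varepsilon$. The resulting word has rank below $(1/2+\varepsilon)n$ and length at most
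$$\frac{1002}{1-2^{-3/2}}\,\lambda\varepsilon^{-3/2}n^{5/2}\le1551\,\lambda\varepsilon^{-3/2}n^{5/2}. \tag{13}$$

*The general case.* If $\varepsilon<2/n$, the claimed bound exceeds $n^3$. A reset word given by the Frankl–Pin bound then suffices. So assume $\varepsilon\ge2/n$.

Let $Q'$ be the set of states that are reachable from every state. It contains the image of any reset word, so it is nonempty. It is closed under all letters, and the automaton restricted to $Q'$ is strongly connected and synchronizing.

Some word of length at most $n^2$ maps $Q$ into $Q'$. Indeed, while the current image has a state outside $Q'$, we can send that state into $Q'$ with fewer than $n$ letters. Each such move lowers the number of states of the image outside $Q'$.

If $|Q'|\le n/2$, this word already has the required rank. Otherwise $\varepsilon\ge1/|Q'|$, and we append the word given by (13) for the restricted automaton. The resulting word has rank at most $(1/2+\varepsilon)|Q'|\le(1/2+\varepsilon)n$. Its length is at most
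$$n^2+1551\,\lambda\varepsilon^{-3/2}n^{5/2}\le1600\,\lambda\varepsilon^{-3/2}n^{5/2}.\qquad∎$$

### Proof of Theorem 2

We may assume that $n$ is large enough that $\varepsilon=(\lambda^2/n)^{1/5}\le1/2$. For this choice,
$$\lambda\varepsilon^{-3/2}n^{5/2}=\varepsilon n^3=n^{14/5}\lambda^{2/5}.$$
Theorem 1 gives a word of rank at most $(1/2+\varepsilon)n$ and length $O(n^{14/5}\lambda^{2/5})$.

At most $\varepsilon n+1$ applications of the Frankl–Pin bound, each costing at most $n^2$ letters, lower the rank to at most $\lfloor n/2\rfloor$. The length is still $O(n^{14/5}\lambda^{2/5})$. This proves the first assertion.

Continuing with the Frankl–Pin bound down to rank one adds at most
$$\sum_{k=2}^{\lfloor n/2\rfloor}\binom{n-k+2}{2}=\binom{n+1}{3}-\binom{\lceil n/2\rceil+2}{3}\le\frac{n^3}{6}-\frac{n^3}{48}=\frac{7}{48}\,n^3$$
letters. ∎

## 7. What remains open

The whole cubic term in Theorem 2 comes from ranks at most $n/2$. Our argument needs rank above $n/2$ in two places: Step 1 requires singleton classes, and inequality (3) uses the same count.

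A natural next goal is to reach rank $\varepsilon n$ with $o(n^3)$ letters for every fixed $\varepsilon>0$. This is equivalent to an $o(n^3)$ bound for reset words, because the remaining compressions cost at most $\varepsilon n^3/2$ letters. Lemma 4 holds for incompressible sets of any density, so it remains available in that range.
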